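\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\K}{\mathbf{k}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
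\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\dist}{dist}

\title[The conjugacy problem for tame automorphisms]{The conjugacy problem for tame automorphisms of affine three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\K$ be a field of characteristic zero. We prove that two conjugate elements of the group $\Tame(\K^3)$ are conjugate by an element whose degree is bounded by a computable function of their degrees. This function does not depend on $\K$. As an application we solve the conjugacy problem in $\Tame(\K^3)$ when $\K$ is a number field or the field of algebraic numbers, and we show that over an algebraically closed field conjugacy is a constructible relation in each degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be a field of characteristic zero. A polynomial automorphism $f\in\Aut(\K^3)$ is given by three polynomials in the variables $x,y,z$, and the largest of their degrees is the \emph{degree} of $f$. We call $f$ \emph{elementary} if it fixes two of the variables and adds to the third one a polynomial in these two. The affine and the elementary automorphisms generate the \emph{tame group} $\Tame(\K^3)$. By the work of Shestakov and Umirbaev \cite{SU}, this is a proper subgroup of $\Aut(\K^3)$, and membership in it can be tested by an algorithm. The subject of this article is its conjugacy problem: given two tame automorphisms $f$ and $g$, decide whether there is a tame change of coordinates $h$ such that $h^{-1}fh=g$. If the degree of $h$ is prescribed, this amounts to solving finitely many polynomial equations. So the main point is to bound that degree.

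In dimension $2$ the situation is well understood. The group $\Aut(\K^2)$ is an amalgamated product, and its action on the associated tree leads to the normal forms of Friedland and Milnor \cite{FM}. Over an algebraically closed field, Furter and Kraft showed that conjugate elements of degree at most $d$ are conjugate by an automorphism of degree at most $d^3$, so that conjugacy classes are constructible in each degree \cite[16.1.7, 16.1.8]{FK}; see also \cite{Bl16}. In the plane Cremona group there are bounds of the same kind for loxodromic elements \cite{BC} and for Halphen twists, but not for all elements \cite{CDX}. In dimension $3$, the conjugacy classes of affine maps were described by Blanc \cite{Bl06}. Lamy and Przytycki proved that finite subgroups of $\Tame(\K^3)$ are linearizable \cite{LP21}, by constructing an action on a $\CAT(0)$ space $\X$, and they later studied the individual isometries of this action in order to obtain the Tits alternative \cite{LP26}. To our knowledge, neither a general bound on conjugators nor a solution of the conjugacy problem was known in dimension $3$.

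For a group acting properly and cocompactly on a $\CAT(0)$ space, the conjugacy problem is solved by the convexity of displacement functions together with the pigeonhole principle \cite[III.$\Gamma$.1]{BH}. The space $\X$, which we recall in Section~\ref{sec:X}, is not locally compact, its quotient is an unbounded Euclidean sector, and its stabilizers are algebraic groups of positive dimension. Convexity is still available, but the pigeonhole principle has to be replaced. Our substitute is the fact that no flat plane of $\X$ has bounded image in the sector (Proposition~\ref{pro:flat}). This statement passes to limits, because an ultralimit of $\X$ is the same space over a larger field (Lemma~\ref{lem:ultra}). It allows us to treat the automorphisms that are not conjugate to an affine map, nor to a map preserving a linear projection (Section~\ref{sec:irr}). The remaining automorphisms have five types of normal forms, for which we bound the conjugators directly (Section~\ref{sec:red}). Finally, the compactness and completeness theorems of first-order logic make all the bounds uniform and computable. We obtain (see Section~\ref{sec:main}):

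\begin{maintheorem}\label{thm:main}
There is a computable function $N\colon\mathbb N\to\mathbb N$ with the following property. Let $\K$ be any field of characteristic zero, and let $f,g$ be elements of degree at most $d$ that are conjugate in $\Tame(\K^3)$. Then $g=h^{-1}fh$ for some $h\in\Tame(\K^3)$ of degree at most $N(d)$.
\end{maintheorem}

Over a number field a bound on the degree does not by itself give an algorithm, since one still has to find rational points. We show that it is enough to look for them on torsors under linear algebraic groups, where a theorem of Sarkisyan \cite{Sar} applies.

\begin{maincorollary}\label{cor:decide}
The conjugacy problem in $\Tame(\K^3)$ is solvable when $\K$ is a number field, the field of real algebraic numbers, or $\overline{\Q}$.
\end{maincorollary}

\begin{maincorollary}\label{cor:constr}
Over an algebraically closed field of characteristic zero, the pairs of elements of degree at most $d$ that are conjugate in $\Tame(\K^3)$ form a constructible set. It is defined over $\Q$ and can be computed from $d$.
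\end{maincorollary}

These statements are about conjugacy inside the tame group, which is a finer relation than conjugacy in $\Aut(\K^3)$. For instance, $D=z^2\partial_y-(1+2yz)\partial_x$ is the Jacobian derivation over $\K[z]$ of the component $y+z(xz+y^2)$ of Nagata's automorphism. So the triangular automorphism $\exp D$ is conjugate in $\Aut(\K^3)$ to a translation, but by Lemma~\ref{lem:regular} no conjugator is tame. The conjugacy problem in the whole group $\Aut(\K^3)$ is not addressed here.

Our proof gives no estimate for the growth of $N$. In view of the two-dimensional case, it is natural to ask whether $N$ can be chosen to be a polynomial.

\section{Preliminaries}

We write $T=T(\K)=\Tame(\K^3)$, and $T_d$ for the set of elements of $T$ of degree at most $d$. The product is composition of maps, and $f^*P=P\circ f$ for a polynomial $P$. Recall that $\deg f^{-1}\le(\deg f)^2$ \cite{BCW}. Unless stated otherwise, \emph{conjugate} means conjugate in $T$. We say that $f$ has \emph{bounded iterates} if $\sup_n\deg f^n<\infty$. A \emph{coordinate} is a component of an automorphism.

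\subsection{Amalgamated products}\label{sec:amalgam}

Let $A\subset T$ be the affine group. We use four other subgroups of $T$, where all the maps are understood to be invertible:
\begin{align*}
B&=\{(ax+P(y,z),\ \phi(y,z));\ \phi\in\Aut(\K^2)\},\\
C&=\{f\in T;\ f^*z\in\K z+\K\},\\
H&=\{(ax+P(y,z),\ by+Q(z),\ cz+c')\},\\
K&=\{(ax+by+P(z),\ a'x+b'y+Q(z),\ cz+c')\}.
\end{align*}
Thus $B$ is the stabilizer of $\K[y,z]$, $C$ is the stabilizer of $\K[z]$, and $H$ is the triangular group. An element of $T$ is \emph{reducible} if it is conjugate to an element of $A\cup B\cup C$, and \emph{irreducible} otherwise.

By \cite[Proposition~3.5]{LP19} we have $C=H*_{H\cap K}K$. By the theorem of Jung and van der Kulk, $\Aut(\K^2)$ is the amalgamated product of its affine and triangular subgroups. A \emph{Hénon product} is a nonempty composition of maps $(y,z)\mapsto(z,p(z)-cy)$ with $c\ne0$ and $\deg p\ge2$. It is a cyclically reduced word in this amalgamated product. Every non-affine element of $\Aut(\K^2)$ is a Hénon product up to composition with affine maps on both sides, and every element is conjugate in $\Aut(\K^2)$ to an affine map, a triangular map or a Hénon product (see \cite[\S2]{FM}; the arguments hold over any field).

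\begin{lemma}\label{lem:amalgam}
Let $f,g$ be cyclically reduced words of length at least $2$ in a group $G_1*_EG_2$. If $fh=hg$, then $h=f^jwe$ with $j\in\Z$, $e\in E$, and $w$ an initial subword of $f$.
\end{lemma}

\begin{proof}
In the Bass--Serre tree, the edges of the axis of $f$ are the cosets $f^jwE$. The edge $E$ lies on the axis of $g$, which $h$ sends to the axis of $f$.
\end{proof}

\subsection{Computable bounds}\label{sec:bounds}

We use the theory of Shestakov and Umirbaev in the form given by Kuroda \cite[Theorem~2.1 and (P6)]{Kur}. If $f=(f_1,f_2,f_3)\in T$ is not affine, then after a permutation of its components there are $a,b,c\in\K$ and a polynomial $\Phi$ such that
\begin{equation}\label{eq:SU}
g_1=f_1+af_3^2+cf_3,\qquad g_2=f_2+bf_3,\qquad g_3=f_3+\Phi(g_1,g_2)
\end{equation}
satisfy $\sum\deg g_i<\sum\deg f_i$.

\begin{lemma}\label{lem:SU}
Each $f\in T_d$ is a product of affine maps and of at most $9d$ elementary maps of degree at most $(3d)^3$. In particular, the condition $f\in T_d$ is expressed by an existential formula in the coefficients of $f$, which is independent of $\K$ and can be computed from $d$.
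\end{lemma}

\begin{proof}
We reach an affine map after at most $3d$ reductions \eqref{eq:SU}, each consisting of three elementary steps. All the intermediate automorphisms have degree at most $3d$, and each elementary factor is the quotient of two of them.
\end{proof}

Formulas are first-order formulas in the language of rings. When an integer $d$ is given, we say that a quantity is \emph{controlled} if it is at most a computable function of $d$ that does not depend on $\K$. Products of a controlled number of automorphisms of controlled degree, and their inverses, have controlled degree.

\begin{lemma}\label{lem:logic}
Let $\Psi_0,\Psi_1,\Psi_2,\dots$ be formulas in the coefficients of a polynomial map $f$ of degree at most $d$, where $\Psi_n$ can be computed from $d$ and $n$. Suppose that, over every field of characteristic zero, each $f$ satisfying $\Psi_0$ satisfies $\Psi_n$ for some $n\ge1$. Then one can always find such an $n$ that is controlled.
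\end{lemma}

\begin{proof}
By the compactness theorem, for some $m$ the sentence $\forall f\,(\Psi_0\Rightarrow\Psi_1\vee\dots\vee\Psi_m)$ holds in all fields of characteristic zero. By the completeness theorem it can be deduced from the axioms of such fields. We find such an $m$ by enumerating the deductions.
\end{proof}

\section{The space of valuations}\label{sec:X}

\subsection{Chambers and stabilizers}

Let $\nabla$ be the set of weights $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ with $\alpha_1\ge\alpha_2\ge\alpha_3>0$ and $\alpha_1\alpha_2\alpha_3=1$. We denote by $|\alpha,\beta|$ the Euclidean distance between $(\log\alpha_i)$ and $(\log\beta_i)$. Then $\nabla$ is a Euclidean sector of angle $\pi/3$, bounded by the \emph{walls} $\alpha_1=\alpha_2$ and $\alpha_2=\alpha_3$. We write $|\alpha|$ for the distance from $\alpha$ to the apex $(1,1,1)$.

Let $\deg_\alpha$ be the degree for which $x,y,z$ have weights $\alpha_1,\alpha_2,\alpha_3$. For $g\in T$, let $g\nu_\alpha$ be the valuation $P\mapsto-\deg_\alpha(g^*P)$. The space $\X=\X(\K)$ is the set of all these valuations, with the length metric obtained by gluing the \emph{chambers} $\{g\nu_\alpha;\ \alpha\in\nabla\}$. We put $o=\nu_{(1,1,1)}$. We need the following results of Lamy and Przytycki \cite{LP21}.

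\begin{enumerate}[(X1)]
\item The space $\X$ is complete and $\CAT(0)$, and $T$ acts on it by isometries. The map $\rho\colon\X\to\nabla$, $g\nu_\alpha\mapsto\alpha$, is well defined and $1$-Lipschitz, and it is an isometry on each chamber (Théorème~1, Corollaire~2.4, Lemme~5.6).

\item The stabilizer $G_\alpha$ of $\nu_\alpha$ consists of the $f\in T$ with $\deg_\alpha f_i\le\alpha_i$ for $i=1,2,3$. It is a linear algebraic group $M_\alpha\rtimes L_\alpha$, where $M_\alpha\subset H$ is unipotent and $L_\alpha$ is the group of block diagonal matrices, with one block for each value of the $\alpha_i$ (Propositions~3.2 and~4.5).

\item For each $\alpha$ there is $\eps(\alpha)>0$ such that the open ball of radius $\eps(\alpha)$ about $\nu_\alpha$ consists of the points $g\nu_\beta$ with $g\in G_\alpha$ and $|\alpha,\beta|<\eps(\alpha)$. For such a point we have $G_\beta\subset G_\alpha$ and $\dist(\nu_\alpha,g\nu_\beta)=|\alpha,\beta|$ (Lemme~5.5, Corollaire~4.8).
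\end{enumerate}

The number $\eps(\alpha)$ is chosen from the locally finite arrangement of curves on which some $\alpha_i$ equals the weighted degree of a monomial in the other variables. In particular it does not depend on $\K$. By (X2), the group $G_\alpha$ is contained in $B$ if $\alpha_1>\alpha_2$, in $C$ if $\alpha_2>\alpha_3$, and in $H$ if both inequalities hold. The stabilizer of $o$ is $A$. Moreover $H\cap T_d\subset G_\alpha$ as soon as $\alpha_1/\alpha_2$ and $\alpha_2/\alpha_3$ are at least $d$.

\subsection{Distances}

\begin{lemma}\label{lem:degree}
If $f\in T$ has degree $d$, then $\log d\le\dist(o,fo)\le54\,d\log(3d)$.
\end{lemma}

\begin{proof}
For a nonconstant polynomial $P$, the function $\mu\mapsto\log(-\mu(P))$ is $1$-Lipschitz on each chamber, hence on $\X$. Taking $P=x,y,z$ gives the first inequality. An elementary map of degree $m$ fixes a point at distance at most $\log m$ from $o$, whose weight is proportional to $(m,1,1)$. So the second inequality follows from Lemma~\ref{lem:SU}.
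\end{proof}

Call a map $\iota$ between metric spaces \emph{radial} if each point $\mu$ has a neighbourhood in which all points $\mu'$ satisfy $\dist(\iota\mu,\iota\mu')=\dist(\mu,\mu')$. By (X3), the map $\rho$ is radial.

\begin{lemma}\label{lem:radial}
A radial map preserves the lengths of paths.
\end{lemma}

\begin{proof}
By compactness, any subdivision of a path can be refined so that, of any two consecutive points, one lies in the neighbourhood attached to the other. For such a subdivision, the sum of consecutive distances is the same for the path and for its image.
\end{proof}

\subsection{Ultralimits}

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Let $\K^\omega$ be the ultrapower of $\K$, and let $\X^\omega$ be the ultralimit of the constant sequence of pointed spaces $(\X,o)$. It is a $\CAT(0)$ space \cite[II.3.10]{BH}. By Lemma~\ref{lem:SU} and \L o\'s's theorem, the elements of $T(\K^\omega)$ are the classes of the sequences $(g_n)$ in $T(\K)$ of bounded degree. Similarly, $G_\alpha(\K^\omega)$ is the ultrapower of $G_\alpha(\K)$.

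\begin{lemma}\label{lem:ultra}
The map $\iota\colon\X(\K^\omega)\to\X^\omega$ that sends $g\nu_\alpha$ to the class of $(g_n\nu_\alpha)$, for $g=(g_n)$, is a $T(\K^\omega)$-equivariant isometry onto $\X^\omega$.
\end{lemma}

\begin{proof}
The map is well defined by Lemma~\ref{lem:degree} and the description of $G_\alpha(\K^\omega)$. If $(g_n\nu_{\alpha^n})$ is a bounded sequence in $\X$, then the weights $\alpha^n$ are bounded and have an $\omega$-limit $\alpha$. The points $g_no$ are then bounded, so the $g_n$ have bounded degree. Hence $\iota$ is onto.

Let $\mu=g\nu_\alpha$ and $\mu'=h\nu_\beta$, and suppose that one of $\dist(\mu,\mu')$ and $\dist(\iota\mu,\iota\mu')$ is less than $\eps(\alpha)$. By (X3), applied over $\K^\omega$ or over $\K$, we have $g_n^{-1}h_n\in G_\alpha$ for $\omega$-almost all $n$. So both distances equal $|\alpha,\beta|$. Therefore $\iota$ is injective, and both $\iota$ and $\iota^{-1}$ are radial. As the two spaces are geodesic, we conclude by Lemma~\ref{lem:radial}.
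\end{proof}

\section{Flats}

A \emph{flat} is a subspace isometric to the Euclidean plane. This section is devoted to the following result.

\begin{proposition}\label{pro:flat}
Over any field of characteristic zero, every flat $F\subset\X$ has unbounded image under $\rho$.
\end{proposition}

We argue by contradiction. We will use the following fact: for $m\ge2$, the $m$-th powers of three pairwise nonproportional linear forms in two variables are linearly independent. Indeed, up to scalars and a change of basis they are $y^m$, $z^m$ and $(y+z)^m$.

\subsection{An extremal point}

Put $p(\alpha)=\alpha_1/\alpha_2$ and $q(\alpha)=\alpha_2/\alpha_3$. Suppose that $\rho(F)$ is bounded, and let $\alpha$ be the point of its closure where $(p,q)$ is maximal for the lexicographic order. Choose $g_n\nu_{\alpha^n}\in F$ with $\alpha^n\to\alpha$. By Lemma~\ref{lem:ultra}, the ultralimit of the $g_n^{-1}F$ is a flat of $\X(\K^\omega)$ through $\nu_\alpha$, whose image lies in the closure of $\rho(F)$. So after changing the field we may assume that $\nu_\alpha\in F$.

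Fix $0<r<\eps(\alpha)$, small enough that every strict inequality between some $\alpha_i$ and the $\alpha$-degree of a monomial persists for the weights within distance $r$ of $\alpha$. Let $\gamma$ be the circle of radius $r$ about $\nu_\alpha$ in $F$. By Lemma~\ref{lem:radial}, its projection is a path of length $2\pi r$ in the circle of radius $r$ about $\alpha$. This forces $p(\alpha)>1$, since otherwise the projection would lie in a wall and would be constant.

We parametrize the circle of radius $r$ about $\alpha$ by an angle $\theta$, so that its points $\beta=\beta(\theta)$ satisfy
\[
\frac{\beta_2}{\beta_1}=\frac{\alpha_2}{\alpha_1}e^{\sigma(\theta)},\qquad
\frac{\beta_3}{\beta_1}=\frac{\alpha_3}{\alpha_1}e^{\tau(\theta)},\qquad
q(\beta)=q(\alpha)e^{\sqrt2\,r\sin\theta},
\]
where $\sigma(\theta)=\sqrt2\,r\cos(\theta-\frac\pi6)$ and $\tau(\theta)=\sqrt2\,r\cos(\theta+\frac\pi6)$. By the maximality of $\alpha$, along $\gamma$ we have
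\[
\theta_0\le\theta<\tfrac{2\pi}3,\qquad\text{where }\theta_0=-\tfrac\pi3\text{ if }q(\alpha)>1,\text{ and }\theta_0=0\text{ if }q(\alpha)=1.
\]
The total variation of $\theta$ along $\gamma$ is $2\pi$.

\subsection{Arches}

Write $G_\theta$ for $G_{\beta(\theta)}\subset G_\alpha$. Call a monomial $y^iz^j$ \emph{critical} if $i\alpha_2+j\alpha_3=\alpha_1$, and \emph{allowed at $\theta$} if it can occur in the first component of an element of $G_\theta$. By (X2), a critical monomial is allowed at $\theta$ exactly when
\begin{equation}\label{eq:allowed}
(1-\kappa)e^{\sigma(\theta)}+\kappa e^{\tau(\theta)}\le1,\qquad\text{where }\kappa=j\alpha_3/\alpha_1.
\end{equation}
The signs of $\sigma$ and $\tau$ give the following description of the allowed critical monomials.
\begin{itemize}
\item For $|\theta|<\pi/3$ there are none.
\item At $-\pi/3$ only a power of $y$ is allowed, and at $\pi/3$ only a power of $z$.
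\item On $[\pi/3,2\pi/3)$ a power of $y$ is never allowed. Since $\sigma$ and $\tau$ decrease on this interval, an allowed monomial stays allowed when $\theta$ increases.
\end{itemize}
The conditions on the other two components depend only on the sign of $\theta$. If $q(\alpha)$ is an integer, then $z^{q(\alpha)}$ can occur in the second component exactly when $\theta\ge0$. If $q(\alpha)=1$, then $y$ can occur in the third component exactly when $\theta=0$. It follows that $G_\theta$ takes finitely many values and is nondecreasing on $(\theta_0,2\pi/3)$. Let $G_+\subset G_{\theta_0}$ be its value for $\theta$ slightly larger than $\theta_0$.

By (X3), the sphere of radius $r$ about $\nu_\alpha$ is a graph whose points at level $\theta$ correspond to the cosets in $G_\alpha/G_\theta$, and $\gamma$ is an embedded cycle in this graph. As $G_\theta$ is nondecreasing, from a point of level $\theta\in(\theta_0,2\pi/3)$ there is only one way up. So all the local minima of $\theta$ along $\gamma$ are at level $\theta_0$. Hence $\gamma$ is a concatenation of $l$ \emph{arches}, the $i$-th of which rises from level $\theta_0$ to some level $\theta_i<2\pi/3$ and comes down again. We have
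\begin{equation}\label{eq:sum}
\sum_{i=1}^l(\theta_i-\theta_0)=\pi.
\end{equation}
The edges going up from level $\theta_0$ correspond to the cosets in $G_\alpha/G_+$. Let $g_iG_+$ and $g_i'G_+$ be the first and the last edge of the $i$-th arch, with indices modulo $l$. Since $\gamma$ is embedded,
\[
w_i:=g_i^{-1}g_i'\in G_{\theta_i}\setminus G_+,\qquad v_i:=g_i'^{-1}g_{i+1}\in G_{\theta_0}\setminus G_+,\qquad w_1v_1\cdots w_lv_l=\id.
\]
We put $m=p(\alpha)>1$ and distinguish two cases.

\subsection{First case: \texorpdfstring{$\alpha_2>\alpha_3$}{a2 > a3}}

Put $n=q(\alpha)$. Let $U\subset G_\alpha$ be the group of maps $(x+P(y,z),y+Q(z),z)$ whose components are $\alpha$-homogeneous. The group $G_+$ consists of the elements of $G_\alpha$ whose $\alpha$-leading part is a diagonal matrix. So each coset of $G_+$ meets $U$, and we may assume that all the $g_i,g_i'$, and hence all the $w_i,v_i$, lie in $U$.

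Then $v_i=(x+c_iy^m,y,z)$ with $c_i\ne0$. In particular $m$ is an integer, and $m\ge2$. Since $G_\theta=G_+$ for $\theta_0<\theta<0$, we have $\theta_i\ge0$. If $\theta_i<\pi/3$, then $n$ is an integer and $w_i=(x,y+b_iz^n,z)$ with $b_i\ne0$. Equation \eqref{eq:sum} leaves two possibilities.

If $l=3$, then all the $\theta_i$ vanish. The relation $w_1v_1w_2v_2w_3v_3=\id$ gives $b_1+b_2+b_3=0$ and
\[
c_3y^m+c_2(y+b_3z^n)^m+c_1(y-b_1z^n)^m=0.
\]
If $l=2$, then $\theta_1+\theta_2=\pi/3$, and we may assume that $\theta_1<\pi/3$. We have $w_2=(x+cz^{mn},y+b_2z^n,z)$ for some $c,b_2\in\K$. The relation $w_1v_1w_2v_2=\id$ gives $b_2=-b_1\ne0$ and
\[
c_2y^m+c\,(z^n)^m+c_1(y+b_2z^n)^m=0.
\]
In both situations we have a nontrivial linear relation between the $m$-th powers of three pairwise nonproportional linear forms in $y$ and $z^n$. This is a contradiction.

\subsection{Second case: \texorpdfstring{$\alpha_2=\alpha_3$}{a2 = a3}}

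Now $G_\alpha$ consists of the maps $(ax+P(y,z),\phi)$ with $\phi$ affine and $\deg P\le m$. The subgroup $G_{\theta_0}$ is defined by $\deg P<m$, and $G_\theta=G_+=G_{\theta_0}\cap H$ for $0<\theta<\pi/3$. Hence $\theta_i\ge\pi/3$, and $w_i^{-1}$ is a triangular map involving a critical monomial. In particular $m$ is an integer, and $m\ge2$. Let $j_i\ge1$ be the least exponent of $z$ in the critical monomials of $w_i^{-1}$.

For $g\in G_\alpha$, write $g^{-1}=(a(x+P),y',z')$. Let $\Pi(g)$ be the homogeneous part of degree $m$ of $P$, and let $\lambda(g)$ be the linear part of $z'$, up to a scalar. Multiplying $g$ on the right by $v_i$ preserves $\Pi(g)$ and changes $\lambda(g)$. Multiplying it by $w_i$ preserves $\lambda(g)$, and adds to $\Pi(g)$ a nonzero form divisible by $\lambda(g)^{j_i}$. Put $\lambda_i=\lambda(g_i)$. Going around $\gamma$, we obtain nonzero forms $\Delta_i$ of degree $m$ such that
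\[
\Delta_1+\dots+\Delta_l=0,\qquad\lambda_i^{j_i}\text{ divides }\Delta_i,\qquad\lambda_i\text{ is not proportional to }\lambda_{i+1}.
\]

By \eqref{eq:sum}, $l$ is $2$ or $3$. If $l=3$, then $\theta_i=\pi/3$ and $j_i=m$ for all $i$, which again contradicts the independence of three $m$-th powers.

If $l=2$, then $\theta_2=\pi-\theta_1$ and $j_1+j_2\le m$. The monomial $y^{m-j_1}z^{j_1}$ is allowed at $\theta_1$. The monomial $y^{m-j_2}z^{j_2}$ is allowed at $\theta_2$, and so is $y^{j_1}z^{m-j_1}$, because the weight of $z$ is at most that of $y$. Put $\kappa=j_1/m\in(0,1)$, $\sigma=\sigma(\theta_1)$ and $\tau=\tau(\theta_1)$. Since $\sigma(\theta_2)=-\tau$ and $\tau(\theta_2)=-\sigma$, the inequalities \eqref{eq:allowed} read
\[
(1-\kappa)e^{\sigma}+\kappa e^{\tau}\le1,\qquad\kappa e^{-\tau}+(1-\kappa)e^{-\sigma}\le1.
\]
Their sum gives $(1-\kappa)\cosh\sigma+\kappa\cosh\tau\le1$, so that $\sigma=\tau=0$. But the functions $\sigma$ and $\tau$ have no common zero. This completes the proof of Proposition~\ref{pro:flat}.\qed

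\section{Irreducible automorphisms}\label{sec:irr}

\subsection{Displacement}

For $f\in T$ and $R\ge0$, let $Y_R(f)$ be the set of points $\mu\in\X$ with $\dist(\mu,f\mu)\le R$. The displacement function is convex \cite[II.6.2]{BH}, so $Y_R(f)$ is convex.

\begin{lemma}\label{lem:thin}
If $u\nu_\alpha\in Y_R(f)$ and $|\alpha|>2R$, then $u^{-1}fu\in B\cup C$.
\end{lemma}

\begin{proof}
We may assume that $u=\id$. Since $\nabla$ has angle $\pi/3$, one of the walls is at distance greater than $R$ from $\alpha$. The geodesic from $\nu_\alpha$ to $f\nu_\alpha$ avoids the preimage of this wall. Suppose that it is the wall $\beta_2=\beta_3$. On the complement of its preimage, the map $g\nu_\beta\mapsto gC$ is well defined by (X2) and locally constant by (X3). Hence $fC=C$. For the other wall we obtain $fB=B$ in the same way.
\end{proof}

The next statement is a strong form of the rank one property. Its proof is a variant of the classical way of producing flats by passing to a limit (compare \cite[III.3]{Bal}). The elements of $T$ that are parabolic, or loxodromic but not of rank one, are analysed in \cite[\S9]{LP26}; we do not use these results.

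\begin{proposition}\label{pro:irr}
Let $f\in T$ be irreducible, and let $d\ge1$. There is an integer $n$, depending on $f$ and $d$, such that every $h\in T$ with $h^{-1}fh\in T_d$ belongs to $\langle f\rangle T_n$.
\end{proposition}

\begin{proof}
Write $Y_R=Y_R(f)$. By Lemma~\ref{lem:thin} we have $|\rho(\mu)|\le2R$ on $Y_R$. Let $\ell$ be the infimum of the displacement of $f$.

We first check that $\ell>0$. Otherwise there are points $u_i\nu_{\alpha^i}$ whose displacement tends to $0$, and we may assume that $\alpha^i\to\alpha$. For large $i$ the point $u_i\nu_\alpha$ is moved by less than $\eps(\alpha)$, so it is fixed by (X3). Then $f$ is conjugate into $G_\alpha$, and is reducible.

Next we claim that there are $\delta,c>0$ such that $\dist(\mu,\langle f\rangle\mu')\le c$ for all $\mu,\mu'\in Y_{\ell+\delta}$. If not, for each $i\ge1$ there are $\mu_i,\mu_i'\in Y_{\ell+1/i}$ with $\dist(\mu_i,\langle f\rangle\mu_i')\ge i$. After moving $\mu_i'$ by a power of $f$, we have $\dist(\mu_i,\mu_i')\le\dist(\mu_i,\langle f\rangle\mu_i')+1$. By the triangle inequality, any two points $\xi,\xi'$ of the segment $[\mu_i,\mu_i']$ then satisfy
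\begin{equation}\label{eq:transverse}
\dist(\xi,f^j\xi')\ge\dist(\xi,\xi')-1\qquad\text{for all }j\in\Z.
\end{equation}
Let $u_i\nu_{\alpha^i}$ be the midpoint of this segment. The weights $\alpha^i$ are bounded, so the automorphisms $u_i^{-1}fu_i$ move $o$ by a bounded amount. By Lemma~\ref{lem:degree} they define an element $f_\omega\in T(\K^\omega)$. Its displacement on $\X^\omega=\X(\K^\omega)$ is everywhere at least $\ell$. Let $\Min(f_\omega)$ be the set where it equals $\ell$. Lemma~\ref{lem:thin}, applied to the $u_i^{-1}fu_i$, shows that $\rho$ is bounded on $\Min(f_\omega)$.

The segments $u_i^{-1}[\mu_i,\mu_i']$ converge to a geodesic line $\Lambda\subset\Min(f_\omega)$, on which \eqref{eq:transverse} holds for $f_\omega$. So $\Lambda$ is not an axis of $f_\omega$. Now $\Min(f_\omega)$ is a product $Z\times\R$ whose $\R$-fibres are the axes \cite[II.6.8]{BH}. The line $\Lambda$ projects onto a geodesic line $\Lambda'\subset Z$, and $\Lambda'\times\R$ is a flat with bounded image under $\rho$. This contradicts Proposition~\ref{pro:flat} and proves the claim.

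Fix $\mu_0\in Y_{\ell+\delta/2}$, and let $\mu\in Y_R$ with $R\ge\ell+\delta$. Move $\mu$ by a power of $f$ so that $\dist(\mu_0,\mu)\le\dist(\langle f\rangle\mu_0,\mu)+1$. Put $t=\delta/(2R)$, and let $\xi\in[\mu_0,\mu]$ be the point at distance $t\dist(\mu_0,\mu)$ from $\mu_0$. By convexity $\xi\in Y_{\ell+\delta}$, so
\[
c\ge\dist(\langle f\rangle\mu_0,\xi)\ge t\dist(\mu_0,\mu)-1.
\]
Hence $Y_R$ lies within bounded distance of the orbit $\langle f\rangle o$. Finally, if $h^{-1}fh\in T_d$, then $ho\in Y_R$ for every $R\ge54\,d\log(3d)$, and we conclude by Lemma~\ref{lem:degree}.
\end{proof}

\subsection{Chains of conjugates}

We now make the bound uniform. The next proposition applies to all elements of $T$, so that we never have to decide whether an element is irreducible.

\begin{proposition}\label{pro:chain}
Let $f,g\in T_d$ be conjugate. There is $u\in T$ of controlled degree such that $u^{-1}fu$ equals $g$ or belongs to $A\cup B\cup C$.
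\end{proposition}

\begin{proof}
Fix integers $R\ge54\,d\log(3d)$ and $d'\ge e^{5R+3}$, computed from $d$. Write $g=h^{-1}fh$. The points $o$ and $ho$ lie in $Y_R(f)$, hence so does the geodesic between them. Subdivide it into steps of length at most $1$ by points $u_i\nu_{\alpha^i}$, $0\le i\le s$, with $u_0=\id$ and $u_s=h$. Let $j$ be the first index with $|\alpha^j|>2R$, or $j=s$ if there is none. For $i\le j$ we have $|\alpha^i|\le2R+1$. So Lemma~\ref{lem:degree} gives
\[
u_i^{-1}fu_i\in T_{d'}\quad(i\le j),\qquad u_i^{-1}u_{i+1}\in T_{d'}\quad(i<j).
\]
By Lemma~\ref{lem:thin}, $u_j^{-1}fu_j$ equals $g$ or lies in $B\cup C$.

Put $S_n(f)=\{u^{-1}fu;\ u\in T_n\}$. Let $\Psi_n$ be the statement that one of the following holds:
\begin{enumerate}[(a)]
\item $S_n(f)$ meets $A\cup B\cup C$;
\item whenever $f'\in S_n(f)$, $v\in T_{d'}$ and $v^{-1}f'v\in T_{d'}$, we have $v^{-1}f'v\in S_n(f)$.
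\end{enumerate}
By Lemma~\ref{lem:SU}, this is a formula in the coefficients of $f$. Over any field of characteristic zero, a reducible $f$ satisfies (a) for some $n$, and an irreducible $f$ satisfies (b) for some $n$ by Proposition~\ref{pro:irr}. By Lemma~\ref{lem:logic}, $\Psi_n$ holds for a controlled $n$. In case (a) we are done. In case (b), induction on $i$ shows that $u_i^{-1}fu_i\in S_n(f)$ for all $i\le j$.
\end{proof}

\section{Reducible automorphisms}\label{sec:red}

\subsection{A lemma in the plane}

The existence of a bound as in (i) below is due, over $\CC$, to Wightwick \cite{Wig}; see also \cite{NW}. We give a proof over any field, which also yields (ii).

\begin{lemma}\label{lem:plane}
Let $P\in\K[y,z]$ be nonconstant.
\begin{enumerate}[\upshape(i)]
\item If $P$ is not a polynomial in a coordinate, then each $\psi\in\Aut(\K^2)$ satisfies $\deg\psi\le\max(\deg P,\deg P\circ\psi)^3$.
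\item If $\phi$ is a Hénon product, then $\max(\deg P\circ\phi^3,\deg P\circ\phi^{-3})\ge2\deg P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi$ be a Hénon product with $s$ factors. Repeating them periodically, we obtain polynomials $u_i$, $i\in\Z$, with
\[
u_0=y,\qquad u_1=z,\qquad u_{i+1}=p_i(u_i)-c_iu_{i-1},\qquad\phi^j=(u_{js},u_{js+1}),
\]
where $c_i\ne0$ and $m_i=\deg p_i\ge2$. We view $\K(y,z)$ as a function field in one variable over $\K(P)$. For a place $v$ of this function field, let $e_i=e_i(v)\ge0$ be the order of the pole of $u_i$. The recurrence shows that, for either choice of sign,
\begin{equation}\label{eq:rule}
e_{i\mp1}\le e_i\quad\Longrightarrow\quad e_{i\pm1}=m_ie_i,
\end{equation}
and also that $m_ie_i\le\max(e_{i-1},e_{i+1})$. Put $n_i=\sum_v\deg(v)e_i(v)$. If $P\in\K[u_i]$, then $n_i=0$, and otherwise $n_i=[\K(y,z):\K(P,u_i)]$. In both cases $n_i$ is the degree of $P$ with respect to $u_{i\pm1}$ in the coordinate system $(u_i,u_{i\pm1})$.

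(i) Let $M=\max(\deg P,\deg P\circ\psi)$. We may assume that $\psi$ is not affine and, after affine changes of coordinates, that $\psi^{-1}=\phi$ is as above. For every place we have $e_0\le n_0\le M$ and $e_{s+1}\le n_{s+1}\le M$. Consider a place where the $e_i$ do not all vanish. By \eqref{eq:rule}, no two consecutive $e_i$ vanish. Let $j$ minimize $e_j$ among $0\le j\le s+1$. By \eqref{eq:rule} the $e_i$ increase as we move away from $j$ in this range, and
\[
\prod_{1\le i<j}m_i\le M,\qquad\prod_{j<i\le s}m_i\le M,\qquad e_i\le M\quad(0\le i\le s+1).
\]
For each $1\le i\le s$ we have $P\notin\K[u_i]$, so there is a place with $e_i>0$, and this place gives $m_i\le M$. Therefore $\deg\psi\le m_1\cdots m_s\le M^3$.

(ii) Put $t=3s$. By \eqref{eq:rule}, we have $e_{t+1}\ge8e_1$ if $e_0\le e_1$, and $e_{-t}\ge8e_0$ if $e_1\le e_0$. Summing over all places, we get
\[
4\deg P\le4(n_0+n_1)\le n_{-t}+n_{t+1}\le\deg P\circ\phi^3+\deg P\circ\phi^{-3}.\qedhere
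\]
\end{proof}

\subsection{Regular derivations}

For a locally nilpotent derivation $D$, we denote by $\exp D$ the automorphism $u$ with $u^*=\sum D^n/n!$. A triangular derivation
\[
D=b(y,z)\partial_x+a(z)\partial_y+c\,\partial_z
\]
is \emph{regular} if $c=0$, $a\ne0$ and $b\notin\K[z]+a\K[y,z]$. Then $a$ is not constant. Regularity is invariant under conjugation by $H$, since for $c=0$ we have $D(x+Q(y,z))=b+aQ_y$.

A triangular derivation that is not regular is conjugate to one of the form $P(y,z)\partial_x$. Indeed, if $c\ne0$, then two integrations with respect to $z$ give a triangular change of coordinates in which $D=c\,\partial_z$, and we permute the variables. If $c=0$ and $a=0$, there is nothing to do. If $c=0$ and $b=b_0(z)+aQ_y$, we replace $x$ by $x-Q$ to get $b_0(z)\partial_x+a(z)\partial_y$. We then apply a matrix in $\SL_2(\K[z])$ given by Euclid's algorithm.

\begin{lemma}\label{lem:regular}
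Let $u=\exp D$ with $D$ regular. If $h\in T$ and $h^{-1}uh\in H$, then $h\in H$.
\end{lemma}

\begin{proof}
Let $\Omega=\{g\nu_\alpha;\ g\in H,\ \alpha\in\nabla\}$. This set meets $\Fix(u)$, and it is closed by (X3). We show that $\Omega\cap\Fix(u)$ is open in $\Fix(u)$.

After conjugating by an element of $H$, it is enough to work near a fixed point $\nu_\alpha$. Then $D=\log u^*$ does not increase $\deg_\alpha$. So if $\alpha_2=\alpha_3$, regularity forces $\deg a=1$, and if $\alpha_1=\alpha_2$, it forces $b=b_1y+b_0(z)$ with $b_1\in\K\setminus\{0\}$. Hence the image $\bar u$ of $u$ in $L_\alpha$ is, in each block, an upper triangular unipotent matrix with a single Jordan block. In each block it preserves only the subspaces of the standard flag.

By (X3), a nearby fixed point has the form $gl\nu_\beta$ with $g\in M_\alpha$, $l\in L_\alpha$ and $G_\beta\subset G_\alpha$. By (X2), the image of $G_\beta$ in $L_\alpha$ is $L_\alpha\cap G_\beta$, which is a standard parabolic subgroup. This subgroup contains $l^{-1}\bar ul$, so it contains $l$. Thus $gl\nu_\beta=g\nu_\beta\in\Omega$, as required.

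Since $\Fix(u)$ is convex, it is contained in $\Omega$. Now $h^{-1}uh$ fixes some $\nu_\beta$ with $\beta_1>\beta_2>\beta_3$. So $h\nu_\beta\in\Omega$, and $h\in HG_\beta=H$.
\end{proof}

\subsection{Normal forms}

A \emph{normal form} is an automorphism of one of the following types.
\begin{enumerate}[(I)]
\item A semisimple element of $\GL_3(\K)$.
\item A map $(a(x+P(y,z)),\phi)$, where $\phi\in\GL_2(\K)$ is semisimple, $P\ne0$ and $P\circ\phi=aP$. If $P$ is a nonconstant polynomial in a coordinate of $\K[y,z]$, we also require that $P\in\K[z]$ and that $\phi$ is diagonal.
\item A product $s\exp D$, where $D$ is regular and $s$ is a diagonal matrix commuting with $\exp D$.
\item A map $(ax+P(y,z),\phi)$, where $\phi$ is a Hénon product.
\item A cyclically reduced word of length at least $2$ in $C=H*_{H\cap K}K$.
\end{enumerate}
Its \emph{size} is the maximum of its degree, of the degrees of the polynomials and of the factors in its description, and of the number of these factors. Being a normal form of given type and of size at most $n$ is expressed by a formula. For type (II), note that a nonconstant $P$ is a polynomial in a coordinate if and only if it is a polynomial in a component of a plane automorphism of degree at most $\deg P$.

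\begin{proposition}\label{pro:normal}
Let $f\in A\cup B\cup C$ have degree at most $d$. Then $f$ is conjugate, by an element of controlled degree, to a normal form of controlled size. If $f\in C$, this normal form can be chosen not of type \textup{(IV)}.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:logic} it is enough to prove that the normal form exists. By Section~\ref{sec:amalgam}, an element of $C$ is conjugate to a normal form of type (V) or into $H\cup K$. An element of $B$ is conjugate to a normal form of type (IV), or to a map $(ax+P,\phi)$ with $\phi$ affine or triangular. So it remains to treat an element $f$ of some $G_\alpha$. Let $f=su$ be its Jordan decomposition in this algebraic group.

A semisimple element $s$ of any $G_\alpha$ is conjugate under $M_\alpha$ to an element of $L_\alpha$. Indeed, fix a value $t$ of the $\alpha_i$. Among the polynomials of $\alpha$-degree at most $t$, those that involve only variables of weight less than $t$ form an $s^*$-stable subspace. Stable complements to these subspaces provide the new coordinates. If $u=\id$, this gives type (I).

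Suppose that $u\ne\id$. After conjugating by an element of $L_\alpha$, we have $u=\exp D$ with $D$ triangular. If $D$ is regular, then $s\in H$ by Lemma~\ref{lem:regular}. By the previous paragraph $s$ can be diagonalized in $H$, which gives type (III).

Otherwise we may assume that $D=P(y,z)\partial_x$, a shape which is preserved under conjugation by $B$. Since $s^*$ preserves $\ker D=\K[y,z]$, we have $s\in B$. As $s$ has bounded iterates, Lemma~\ref{lem:plane}(ii) shows that its action on $(y,z)$ is conjugate to an affine or triangular one. So $s$ is conjugate in $B$ into some $G_\beta$ with $\beta_1>\beta_2$, and then into $L_\beta$. If $P$ is a nonconstant polynomial in a coordinate, we first make this coordinate equal to $z$. Then $s^*$ preserves $\K[z]$, so $s\in H$, and we diagonalize $s$ in $H$. In all cases we get $s=(ax,\phi)$, and $su=us$ means that $P\circ\phi=aP$. This gives type (II).
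\end{proof}

The normal forms of types (I), (II), (III) have bounded iterates. Those of type (IV) do not, by Lemma~\ref{lem:plane}(ii). Neither do those of type (V): by Lemma~\ref{lem:logic} the elements of $C\cap T_d$ have controlled length in the amalgamated product, whereas the lengths of the powers of a cyclically reduced word are unbounded.

\subsection{Bounded iterates}

\begin{proposition}\label{pro:bounded}
Let $f,g$ be conjugate normal forms of size at most $d$, with bounded iterates. Then they have the same type, and they are conjugate by an element of controlled degree.
\end{proposition}

\begin{proof}
Write the Jordan decompositions as $f=s\exp D$ and $g=s'\exp D'$, and suppose that $hf=gh$. By the uniqueness of the Jordan decomposition of a locally finite operator, we have
\[
hs=s'h,\qquad Dh^*=h^*D'.
\]
So $D=0$ if and only if $D'=0$. By Lemma~\ref{lem:regular}, $D$ is regular if and only if $D'$ is. Hence the types agree. We put primes on the data describing $g$.

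\emph{Type} (I). The differential of $h$ at the origin is a linear conjugator.

\emph{Type} (II). Since $h^*$ preserves the common kernel $\K[y,z]$ of $D$ and $D'$, we have $h=(cx+Q,\psi)\in B$. The relations above give
\[
a=a',\qquad\psi\phi=\phi'\psi,\qquad cP=P'\circ\psi.
\]
Conversely, these equalities imply that $(cx,\psi)$ is a conjugator. If $P$ is constant, we can replace $\psi$ by its differential at the origin. If $P$ is a nonconstant polynomial in a coordinate, then so is $P'$, and both lie in $\K[z]$. Then $\psi=(c_2y+R(z),c_3z+c_4)$, and since $\phi$ and $\phi'$ are diagonal we can replace $R$ by $0$. In these two cases we obtain an affine conjugator. In the remaining case $\deg\psi\le d^3$ by Lemma~\ref{lem:plane}(i).

\emph{Type} (III). Write $D=b\,\partial_x+a\,\partial_y$. By Lemma~\ref{lem:regular},
\[
h=(c_1x+Q(y,z),\ c_2y+R(z),\ c_3z+c_4).
\]
Hence $s=s'$. Writing $s=(s_1x,s_2y,s_3z)$, we have $s^*Q=s_1Q$, $s^*R=s_2R$ and $s^*a=s_2a$. Perform the division $R=c_2Sa+R_0$ in $\K[z]$, with $\deg R_0<\deg a$. Its uniqueness gives $s^*S=S$, so $\exp(-SD)\in H$ commutes with $f$. Replacing $h$ by $h\exp(-SD)$, we may assume that $\deg R<\deg a$. The map $(x-Q(0,z)/c_1,y,z)$ also commutes with $f$, so we may further assume that $Q(0,z)=0$. Evaluating $Dh^*=h^*D'$ at $x$, we find
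\[
aQ_y=b'(c_2y+R,\ c_3z+c_4)-c_1b,
\]
so the degree of $Q$ is controlled.
\end{proof}

\subsection{Invariant projections}

We now show that for types (IV) and (V) the invariant projection is unique. We use standard facts on locally nilpotent derivations, for which we refer to \cite{Fre}. In particular we use Rentschler's theorem: the kernel of a nonzero locally nilpotent derivation of $\K[y,z]$ is generated by a coordinate.

\begin{lemma}\label{lem:uniqueB}
Let $f=(ax+P,\phi)$ be of type \textup{(IV)}. If $h\in T$ and $h^{-1}fh\in B$, then $h\in B$.
\end{lemma}

\begin{proof}
The derivation $\partial=(h^*)^{-1}\partial_xh^*$ is locally nilpotent, and $f^*$ commutes with it up to a scalar. Grade $\K[x,y,z]$ by the degree in $x$. The top homogeneous component $\bar\partial$ of $\partial$, of degree $j\ge-1$, is locally nilpotent, and $(ax,\phi)^*$ commutes with it up to a scalar.

Suppose that $j\ge0$. Then $x$ divides $\bar\partial x$, so $\bar\partial x=0$. Hence $\bar\partial=x^j\partial_0$ for a nonzero locally nilpotent derivation $\partial_0$ of $\K[y,z]$. Its kernel $\K[w]$ is preserved by $\phi^*$, so $w\circ\phi^{\pm3}\in\K w+\K$. This contradicts Lemma~\ref{lem:plane}(ii). Therefore $j=-1$ and $\ker\partial=\K[y,z]$, which means that $h\in B$.
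\end{proof}

\begin{lemma}\label{lem:uniqueC}
Let $f\in C$. If $h^{-1}fh\in C$ for some $h\in T\setminus C$, then $f$ has bounded iterates.
\end{lemma}

\begin{proof}
Write $h^{-1}=(x',y',w)$. Then $f^*w\in\K w+\K$. As $h\notin C$, we have $w\notin\K[z]$ and $z\notin\K[w]$.

We first show that the components of the $f^n$ have bounded degree in $(x,y)$. Write $f^n=(\psi_n,t_n(z))$, where $t_n$ is affine and $\psi_n$ is an automorphism of the plane over the field $\K(z)$. Put $w_n=w(x,y,t_n(z))$. Then $w_n\circ\psi_n\in\K w+\K$, so $w_n$ and $w_n\circ\psi_n$ have the same degree in $(x,y)$ as $w$. If $w$ is not a polynomial in a coordinate of $\K(z)[x,y]$, then neither is $w_n$, and we conclude by Lemma~\ref{lem:plane}(i). Otherwise, write $\K(z)[x,y]=\K(z)[X,Y]$ with $w\in\K(z)[Y]$. The ring automorphism $f^*$ preserves $\K(z)$, and it preserves $\K(z)[Y]$, which is the algebraic closure of $\K(z)[w]$ in $\K(z)[X,Y]$. So $f^*Y=bY+c$ and $f^*X=aX+Q(Y)$, with coefficients in $\K(z)$. Thus $f^*$ preserves a degree with suitable positive weights on $X$ and $Y$, and we conclude again.

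By symmetry, the components of the $f^n$ also have bounded degree in $(x',y')$ when they are expressed in $x',y',w$. Let $m$ bound both degrees, and let $V$ be the vector space of all polynomials satisfying these two bounds. Restriction to the $m+1$ planes $w=0,\dots,w=m$ maps $V$ to a finite-dimensional space. An element of the kernel is divisible by $w(w-1)\cdots(w-m)$, whose degree in $(x,y)$ exceeds $m$, so it is zero. Hence $V$ has finite dimension, and $f$ has bounded iterates.
\end{proof}

\subsection{Unbounded iterates}

\begin{proposition}\label{pro:unbounded}
Let $f,g$ be normal forms of size at most $d$, both of type \textup{(IV)} or both of type \textup{(V)}. If $h\in T$ and $fh=hg$, then $f^jh$ has controlled degree for some $j\in\Z$.
\end{proposition}

\begin{proof}
\emph{Type} (IV). Write $f=(ax+P,\phi)$ and $g=(a'x+P',\phi')$. By Lemma~\ref{lem:uniqueB}, $h=(cx+Q,\psi)$ with $\phi\psi=\psi\phi'$. By Lemma~\ref{lem:amalgam}, after multiplying $h$ by a power of $f$, the degree of $\psi$ is controlled. The first component of $fh=hg$ gives
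\[
Q\circ\phi'-aQ=P\circ\psi-cP',
\]
and the right-hand side has controlled degree. By iteration, the polynomials $Q\circ\phi'^{\pm3}-a^{\pm3}Q$ have degree at most a controlled number $M$. If $\deg Q>M$, then $\deg Q\circ\phi'^{\pm3}=\deg Q$, contrary to Lemma~\ref{lem:plane}(ii).

\emph{Type} (V). By Lemma~\ref{lem:uniqueC} we have $h\in C$. Put $E=H\cap K$. By Lemma~\ref{lem:amalgam}, after replacing $f$ by a cyclic permutation, it is enough to show that $\deg e\le d$ whenever $e\in E$ and $fe=eg$. In this situation the reduced words $f=f_1\cdots f_s$ and $g=g_1\cdots g_s$ have the same length, and there are $e_i\in E$ with
\[
f_ie_i=e_{i-1}g_i,\qquad e_0=e_s=e.
\]
We take the indices modulo $s$. Let $P_i(z)$ and $Q_i(z)$ be the first two components of $e_i(0,0,z)$. Let $n$ be the largest degree of all the $P_i$ and $Q_i$, and suppose that $n>d$. We evaluate $f_ie_i=e_{i-1}g_i$ at $(0,0,z)$. Below, $\equiv$ denotes equality modulo polynomials of degree at most $d$, and $t,t'$ are invertible affine functions of $z$.

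If $f_i\in K\setminus E$, we get
\[
P_{i-1}\circ t\equiv aP_i+bQ_i,\qquad Q_{i-1}\circ t\equiv a'P_i+b'Q_i,\qquad\text{with }a'\ne0.
\]
So if $Q_{i-1}$ and $Q_i$ have degree less than $n$, then so do $P_i$ and $P_{i-1}$. Since the letters alternate between $K$ and $H$, it follows that some $Q_j$ has degree $n$.

This index $j$ equals $i-1$ or $i$ for a letter $f_i=(ax+R(y,z),by+S(z),\dots)$ in $H\setminus E$. For this letter we get
\[
P_{i-1}\circ t\equiv aP_i+R(Q_i,t'),\qquad Q_{i-1}\circ t\equiv bQ_i.
\]
Hence $\deg Q_i=n$ and $\deg R(Q_i,t')\le n$. Let $R_m(z)y^m$ be the leading term of $R$ with respect to $y$. As $f_i\notin K$, either $m\ge2$, or $m=1$ and $R_1$ is not constant. As $\deg R\le d<n$, we obtain $\deg R(Q_i,t')=mn+\deg R_m>n$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:mixed}
If $f=(ax+P,\phi)$ is of type \textup{(IV)} and is conjugate into $C$, then $f$ is conjugate to $(ax+c,\phi)$ for some $c\in\K$.
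\end{lemma}

\begin{proof}
There is a nonconstant polynomial $w=\sum_{i\le m}w_i(y,z)x^i$, with $w_m\ne0$, such that $f^*w=\lambda w+\lambda'$ for some $\lambda,\lambda'\in\K$. By Lemma~\ref{lem:plane}(ii) we have $m\ge1$. Then $a^mw_m\circ\phi=\lambda w_m$, so by the same lemma $w_m$ is constant. We may assume that $w_m=1$, and we have $\lambda=a^m$. Comparing the coefficients of $x^{m-1}$, we find that $mP+w_{m-1}\circ\phi-aw_{m-1}$ is constant. So $x'=x+w_{m-1}/m$ satisfies $f^*x'\in ax'+\K$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Proposition~\ref{pro:chain} to $(f,g)$ and to $(g,f)$. Either we obtain a conjugator of controlled degree, or we may assume that $f$ and $g$ belong to $A\cup B\cup C$. By Proposition~\ref{pro:normal}, we may then assume that they are normal forms of controlled size.

If they have bounded iterates, we conclude by Proposition~\ref{pro:bounded}. If they are both of type (IV) or both of type (V), we conclude by Proposition~\ref{pro:unbounded}. Suppose finally that $f$ is of type (IV) and $g$ is of type (V). By Lemma~\ref{lem:mixed} and Proposition~\ref{pro:unbounded}, $f$ is conjugate to some $(ax+c,\phi)$ by an element of controlled degree. After a permutation of the variables this map lies in $C$. Since its iterates are unbounded, Proposition~\ref{pro:normal} conjugates it, with the same control, to a normal form of type (V). We conclude by Proposition~\ref{pro:unbounded} again.
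\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:constr}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:SU}, conjugacy of $f,g\in T_d$ is expressed by a formula that can be computed from $d$. It remains to eliminate the quantifiers.
\end{proof}

For number fields we use the following result. Given a linear algebraic group $G$ over a number field, there is an algorithm that decides whether two Galois $1$-cocycles with values in $G$ are cohomologous. Sarkisyan \cite{Sar} proved this assuming the Hasse principle for simply connected semisimple groups, which is now a theorem of Kneser, Harder and Chernousov \cite[Theorem~6.6]{PR}. In particular, one can decide whether a $G$-torsor has a rational point.

\begin{proof}[Proof of Corollary~\ref{cor:decide}]
Over $\overline\Q$ and over the real algebraic numbers, the truth of the formula in the previous proof is decidable. So let $\K\subset\CC$ be a number field, and let $f,g\in T_d(\K)$. By the same formula we can test whether they are conjugate in $T(\CC)$, and we assume that they are. Let $Z$ be the centralizer of $f$ in $T(\CC)$.

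Call \emph{test set} a constructible set $V$ of solutions $h\in T(\CC)$ of $fh=hg$, of bounded degree and defined over $\K$, which has a $\K$-point if $f$ and $g$ are conjugate in $T(\K)$. Given a test set, we run the following procedure. We write $V$ as a finite union of irreducible locally closed sets $V_i$, defined over $\overline\Q$ and permuted by the Galois group of $\K$. Let $S\subset Z$ be the product of the sets $V_iV_i^{-1}$, in some order. We compute the constructible sets $S^n$ until one of them is a group $G$. By the usual argument \cite[Proposition~2.2]{Bor}, this happens as soon as the dimensions of the $S^n$ are bounded.

Suppose that it happens. Then $G$ is the group generated by the $V_iV_i^{-1}$, so it is an algebraic group defined over $\K$. It is linear, because it acts faithfully on a finite-dimensional space of polynomials. Each $V_i$ lies in one coset $Gh_i$, and these cosets consist of conjugators. By Lemma~\ref{lem:descent} below, their $\K$-points belong to $T(\K)$. So $f$ and $g$ are conjugate in $T(\K)$ if and only if some $Gh_i$ has a $\K$-point. A coset that is not Galois invariant has none, and an invariant coset is a $G$-torsor over $\K$. Hence Sarkisyan's algorithm gives the answer.

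We now run two processes in parallel, and we show that one of them stops.

The first process applies the procedure to the set of all solutions in $T_{N(d)}(\CC)$, which is a test set by Theorem~\ref{thm:main}. Suppose that $f$ has unbounded iterates. Then, over $\CC$, it is irreducible or conjugate to a normal form of type (IV) or (V). By Propositions~\ref{pro:irr} and~\ref{pro:unbounded}, we have $Z\subset\langle f\rangle T_m(\CC)$ for some $m$. So each $S^n$ is covered by countably many constructible sets of dimension at most $\dim T_m(\CC)$. As $\CC$ is uncountable, $\dim S^n\le\dim T_m(\CC)$, and the process stops.

The second process searches $T(\K)$ for conjugates of $f$ and $g$ that are normal forms of types (I), (II) or (III), and replaces $f$ and $g$ by them. The condition in type (II) can be tested over $\CC$. Indeed, by Rentschler's theorem, $P$ is a polynomial in a coordinate if and only if $P_y\partial_z-P_z\partial_y$ is locally nilpotent, and this does not depend on the field. Suppose that $f$ has bounded iterates. Then so does $g$. By Lemma~\ref{lem:degree} they have bounded orbits in $\X(\K)$, so each of them fixes a point \cite[II.2.8]{BH}, and the search succeeds by Proposition~\ref{pro:normal}. If the types differ, then $f$ and $g$ are not conjugate. Otherwise the proof of Proposition~\ref{pro:bounded} provides a test set:
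\begin{itemize}
\item in type (I), and in type (II) when $P$ is a polynomial in a coordinate, the set of affine solutions;
\item in type (II) otherwise, the set of solutions of the form $(cx,\psi)$, which has bounded degree by Lemma~\ref{lem:plane}(i);
\item in type (III), the set of solutions in $G_\beta$, where $\beta_1/\beta_2$ and $\beta_2/\beta_3$ are integers larger than the bound of Theorem~\ref{thm:main} for the new pair $(f,g)$.
\end{itemize}
Each of these sets is a coset of an algebraic subgroup of $Z$, so the procedure stops when applied to it.
\end{proof}

\section{Appendix: change of field}

The following consequence of Kuroda's work was used in the last proof. We include the argument for completeness.

\begin{lemma}\label{lem:descent}
Let $\K$ be a subfield of $\CC$. If $f\in T(\CC)$ has its coefficients in $\K$, then $f\in T(\K)$.
\end{lemma}

\begin{proof}
We argue by induction on the sum of the degrees of the components of $f$, the affine case being clear. If $f$ is not affine, it admits a reduction \eqref{eq:SU} over $\CC$. More precisely, by \cite[Theorem~2.1]{Kur}, either it admits one with $a=b=c=0$, or it admits one satisfying the Shestakov--Umirbaev condition of that paper. In the second case $a,b,c$ are uniquely determined by $(f_1,f_2,f_3)$ \cite[(P11)]{Kur}. So they are fixed by $\Aut(\CC/\K)$, and they belong to $\K$.

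In both cases $g_1$ and $g_2$ have their coefficients in $\K$. The condition $\deg(f_3+\Phi(g_1,g_2))\le\deg g_3$ is a system of linear equations over $\K$ in the coefficients of $\Phi$. It has a solution over $\CC$, hence one over $\K$. Thus $f$ admits a reduction over $\K$. The reduced automorphism still belongs to $T(\CC)$, and we conclude by induction.
\end{proof}

\end{document}
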